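\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Rationally connected varieties\\ with no liftable birational model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A separably rationally connected variety in characteristic $p$ need not lift to characteristic zero. We show that this defect cannot always be removed by a birational transformation. In every characteristic we construct separably rationally connected varieties none of whose smooth projective birational models lifts to characteristic zero or to the Witt vectors of length two.
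\end{abstract}

\section{Introduction}

Serre \cite{Se} answered Grothendieck's lifting question by constructing a smooth projective variety in characteristic $p$ with no lifting to characteristic zero. His argument uses the fundamental group. So does the argument of van Dobben de Bruyn \cite{vD}, who found surfaces which are not even dominated by a liftable smooth proper variety.

Separably rationally connected varieties are simply connected, but they may also fail to lift. Achinger and Zdanowicz \cite{AZ} gave rational examples, and Totaro \cite{To} gave homogeneous Fano varieties violating Kodaira vanishing. These varieties are birational to projective space, which lifts. Indeed, liftability is not a birational invariant in dimension $\geqslant 3$ \cite{LS}. This leaves the following question.

\begin{Quest}\label{Q}
Is every smooth projective separably rationally connected variety birational to a smooth projective variety which lifts to characteristic zero, or at least to one which lifts to $W_2(k)$?
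\end{Quest}

The answer is positive for surfaces, since they are rational. To our knowledge no counterexample was known in any dimension or characteristic. The recent obstruction of \cite{HZ} concerns the cohomology ring of one model, and the irregular Fano fourfold of \cite{WW} is not separably rationally connected by \cite{Go}. We answer both parts of Question \ref{Q} negatively in every characteristic.

Let $k$ be algebraically closed of characteristic $p$. Put $\ell=2$ if $p$ is odd, $\ell=3$ if $p=2$, and $G=\ZZ/\ell$. In Section 3 we construct a Fano weighted hypersurface $F$ of any large dimension $n$. In Section 4 we construct a smooth $G$-surface $T$ with $K_T$ nef and $T/G$ birational to $\PP^2$. A \emph{model over $T$} is a smooth projective $G$-surface $T'$ with an equivariant birational morphism to $T$. Let $G$ permute the factors of $F^\ell$ cyclically, and set
\[
X(T')=(F^\ell\times T')/G.
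\]

\begin{Th}\label{TechTh}
Let $n$ be larger than an absolute constant. Then the varieties $X(T')$ are $\QQ$-factorial, terminal, Cohen--Macaulay and smooth in codimension $2$. Moreover:
\begin{enumerate}[(i)]
\item Let $\MM$ be a mobile linear system on $X(T)$ which defines a birational map. Then there are a model $T'$ over $T$ and $c\in\QQ_{>0}$ such that, for the transform $\MM'$ of $\MM$, the pair $(X(T'),c\MM')$ is canonical and $K_{X(T')}+c\MM'$ is nef.
\item No $X(T')$ lifts to an Artin local ring in which $p\neq 0$.
\end{enumerate}
\end{Th}

\begin{Th}\label{MainTh}
There is an integer $m_0$ with the following property. For every $m\geqslant m_0$ and every algebraically closed field $k$ of positive characteristic, there is a smooth projective separably rationally connected $k$-variety of dimension $6m+2$ such that no smooth projective variety birational to it lifts to $W_2(k)$, and none lifts to characteristic zero, even formally.
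\end{Th}

Part (i) of Theorem \ref{TechTh} is a form of birational rigidity. It follows from a bound on multiplicities of divisors which holds on \emph{every} fiber. Bounds on every fiber of a Fano fibration were used by Krylov \cite{Kr} to exclude birational models of Fano type. Our weights are large enough to make the bound elementary in all characteristics. Part (ii) reduces to the non-liftability of the configuration of points and lines of $\PP^2(\mathbb F_p)$, which is also used in \cite{AZ}.

To deduce Theorem \ref{MainTh} we show that a lifting of any smooth projective model $Y$ induces a lifting of some $X(T')$. The difficulty is that $Y\dashrightarrow X(T')$ need not be a morphism. For threefolds with $p>5$, Hacon and Witaszek \cite{HW} carry liftings through the minimal model program, assuming resolution in dimension four. Neither tool is available in our dimensions. We use obstruction classes for $W_2(k)$. For characteristic zero we combine Bhatt's vanishing theorem \cite{Bh} with Siu's inductive method of extending sections \cite{Siu}.

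\section{Preliminaries}

We write $\Lambda$ for an Artin local ring with residue field $k$. Liftings are flat. A smooth projective variety \emph{lifts to characteristic zero} if, after replacing $k$ by an algebraically closed extension, it is the special fiber of a smooth formal scheme over a complete discrete valuation ring $R$ of characteristic zero with residue field $k$. Any ramification is allowed. A lifting over a Noetherian local domain of characteristic zero gives such a lifting by base change.

We write $a(E,X)$ for the discrepancy of a divisor $E$ over $X$, and $a(E,X,c\MM)=a(E,X)-c\ord_E\MM$. The pair $(X,c\MM)$ is \emph{canonical} if this number is nonnegative for all exceptional $E$. Canonical divisors on birational models are chosen compatibly.

The first lemma is standard, see for example \cite{LS}.

\begin{Lemma}\label{Push}
Let $f\colon U\to X$ be a morphism of varieties with $R^1f_*\OO_U=0$, and let $\mathcal U$ be a lifting of $U$ to $\Lambda$. Then $f_*\OO_{\mathcal U}$ is flat over $\Lambda$ with reduction $f_*\OO_U$. In particular, if $f_*\OO_U=\OO_X$, it defines a lifting of $X$, functorially in $\mathcal U$.
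\end{Lemma}
\begin{proof}
By induction on length, $R^1f_*(\OO_{\mathcal U}\otimes N)=0$ for every finite $\Lambda$-module $N$. So the functor $N\mapsto f_*(\OO_{\mathcal U}\otimes N)$ is exact, and therefore equals $f_*\OO_{\mathcal U}\otimes N$.
\end{proof}

The lemma applies when $X$ is Cohen--Macaulay and $U$ is an open subset whose complement has codimension $\geqslant3$.

\begin{Lemma}\label{Mult}
Suppose that $X$ is \'etale locally of the form $V/\Gamma$, where $V$ is smooth, $\Gamma$ has order prime to $p$, and the fixed locus of every nontrivial element has codimension $\geqslant 2|\Gamma|$. Then $X$ is $\QQ$-factorial, terminal, Cohen--Macaulay and smooth in codimension $2$. If the base ideal of a mobile linear system $\MM$ has order at most $1/(2c)$ at every point of every chart $V$, then $(X,c\MM)$ is canonical.
\end{Lemma}
\begin{proof}
Only the assertions on discrepancies need a proof. Let $E$ be exceptional over $X$, and let $E'$ be a divisor over a chart $V$ lying above $E$, with ramification index $e$. The ramification is tame, so
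\[
a(E,X)+1=\frac{a(E',V)+1}{e},\qquad \ord_E\MM=\frac{\ord_{E'}\MM}{e}.
\]
The center of $E'$ has codimension $\geqslant 2$ and is fixed by the inertia group, so it has codimension $\geqslant 2e$. Hence $a(E',V)+1\geqslant 2e$, and $a(E,X)\geqslant1$.

An effective $\QQ$-divisor of multiplicity $\leqslant 1$ on a smooth variety is log canonical. This holds in any characteristic, as one sees by successively blowing up the centers of a valuation. Therefore $c\ord_E\MM\leqslant\frac12(a(E,X)+1)\leqslant a(E,X)$.
\end{proof}

We use the Noether--Fano method in the following form.

\begin{Lemma}\label{NF}
Let $\varphi\colon Y\dashrightarrow X$ be a birational map of projective varieties, with $Y$ smooth and $X$ normal and $\QQ$-factorial. Let $M$ be very ample on $Y$, and let $\MM$ be the transform of $|M|$. Suppose that $(X,c\MM)$ is canonical and $K_X+c\MM$ is nef. Let $f\colon W\to Y$ and $g\colon W\to X$ be a normal projective model dominating both. Then $\varphi^{-1}$ contracts no divisor, and
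\[
\Theta=f^*(K_Y+cM)-g^*(K_X+c\varphi_*M)\quad\text{and}\quad f^*K_Y-g^*K_X
\]
are effective and $g$-exceptional.
\end{Lemma}
\begin{proof}
Take $M$ general in its linear system. The coefficient of $E$ in $\Theta$ is $a(E,X,c\MM)-a(E,Y)$. Thus $f_*\Theta\geqslant0$. Since $-\Theta$ is $f$-nef, the negativity lemma gives $\Theta\geqslant0$. Hence
\[
0\leqslant a(E,Y)\leqslant a(E,X,c\MM)\leqslant a(E,X).
\]
If $E$ is a divisor on $X$, all these numbers vanish, so $E$ is a divisor on the smooth variety $Y$.
\end{proof}

\section{The Fano fiber}

In this section we construct $F$. All lower bounds on $n$ are independent of $p$.

Let $a<b$ be two of the primes $53,59,61$, both different from $p$. For large $n$ the Chinese remainder theorem gives $\alpha,\beta\geqslant n/3$ with $\alpha+\beta=n+1$ such that
\[
d=a\alpha+b\beta-1
\]
is divisible by $ab$. Let $\PP$ be the weighted projective space with $\alpha$ coordinates $x_i$ of weight $a$, $\beta$ coordinates $z_j$ of weight $b$, and one coordinate $y$ of weight $d$. Let $F\subset\PP$ be given by a general form of degree $2d$,
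\[
Q=y^2+yQ_d(x,z)+Q_{2d}(x,z).
\]
Put $\mathcal R=k[x,z,y]/(Q)$ and $\widehat F=\operatorname{Spec}\mathcal R\setminus\{0\}$.

\begin{Lemma}\label{Fbasic}
The variety $\widehat F$ is smooth. The $\mathbb G_m$-action on it is free except along $\{z=0\}$ and $\{x=0\}$. These loci have codimensions $\beta,\alpha$ and stabilizers $\mu_a,\mu_b$. We have $\operatorname{Cl}F=\ZZ\cdot\OO(1)$ and $K_F=\OO(-1)$. There is a projective resolution $\widetilde F\to F$, and $H^i(F,\OO)=H^i(\widetilde F,\OO)=0$ for $i>0$.
\end{Lemma}
\begin{proof}
The forms of degree $2d$ embed every torus orbit of $\PP$, and the cone over an orbit is smooth over it. Bertini's theorem, applied to each orbit, shows that $\widehat F$ is smooth. The stabilizers are read off from the weights. The ring $\mathcal R$ is factorial by Grothendieck's theorem on isolated hypersurface singularities of dimension $\geqslant4$. This gives the class group. Adjunction gives $K_F$, and the ideal sequence of $F$ gives $H^i(F,\OO)=0$.

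\'Etale locally, each singularity of $F$ is the product of a smooth variety and a cone over a Veronese variety. Blowing up the singular locus gives a resolution with no higher direct images of $\OO$.
\end{proof}

\begin{Lemma}\label{Order}
A nonzero element $u\in\mathcal R_\nu^{\otimes\ell}$ vanishes to order at most $\nu/2$ at every point $\xi\in\widehat F^\ell$.
\end{Lemma}
\begin{proof}
The domain $\mathcal R^{\otimes \ell}$ is free of rank $2^\ell$ over $k[x,z]^{\otimes\ell}$. The norm of $u$ is a nonzero polynomial of ordinary degree at most $\ell2^\ell\nu/a\leqslant\nu/2$. Choose an affine line through the image of $\xi$ on which the norm is not identically zero. Its preimage $C$ is finite and flat over the line, so $\OO_C/(u)$ has length at most $\nu/2$. As $C$ has dimension one at $\xi$, this length is at least the order of $u$ at $\xi$.
\end{proof}

The next lemma is a weighted analogue of Zhu's theorem on general Fano hypersurfaces \cite{Zhu}.

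\begin{Lemma}\label{Free}
For large $n$ the smooth locus of $F$ contains a very free rational curve.
\end{Lemma}
\begin{proof}
We choose the curve first and the hypersurface afterwards. Put $\nu=n+1$ and $h=\lceil\sqrt{a\nu}\,\rceil$. Let $I$ be the set of integers in $[0,a\nu]$ which are at most $h$, at least $a\nu-h$, or divisible by $h$. Then $|I|\leqslant3h+3\leqslant\alpha$, and $I+I$ contains all integers in $[0,2a\nu]$. Index $|I|$ of the coordinates $x_i$ by $I$, and define $\gamma\colon\PP^1\to\PP$ by
\[
x_i=s^{a\nu-i}t^i\ \ (i\in I),\qquad z_1=s^{b\nu},\qquad z_2=t^{b\nu},
\]
with all other coordinates zero. For $j\geqslant2$, products of $j$ of the $x_i$ span all binary forms of degree $ja\nu$. So $\gamma$ is an embedding into the smooth locus of $\PP$. Let $N$ be its normal bundle. Twists below are by $\OO_{\PP^1}(1)$.

We claim that every section of $N^*(2d\nu)$ is the differential of a form of degree $2d$ vanishing on $\gamma$. Let $\PP'\subset\PP$ be the subspace of the coordinates used above, and let $N'$ be the normal bundle of $\gamma$ in $\PP'$. Then $N$ is the sum of $N'$ and of one line bundle $\OO(w\nu)$ for each unused coordinate, where $w$ is its weight.

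For an unused coordinate write $2d-w=ia+jb$ with $0\leqslant j<a$. Since $n$ is large, $ia\geqslant jb$. Products of $i$ of the $x$'s with $z_1^j$ or $z_2^j$ then span all binary forms of degree $(2d-w)\nu$. Multiplying by the unused coordinate proves the claim for its summand.

The sheaf $\OO_{\PP'}(ab)$ is very ample, and embeds $\gamma$ as a rational normal curve in its span. So the equations of $\gamma$ of degree $2ab$ generate $N'^*(2ab\nu)$. Let $\mathcal K$ be the kernel of this surjection from a trivial bundle. It has no positive summand, and its degree is at least $-2ab\nu|I|$. Since $|I|=O(\sqrt n)$ and $d\geqslant n$, we get $H^1(\mathcal K((2d-2ab)\nu))=0$. The forms of degree $2d-2ab$ restrict onto all binary forms of degree $(2d-2ab)\nu$, so the claim holds for $N'$ too.

Write $N=\bigoplus_{i=1}^n\OO(n_i)$. The Euler sequence gives $n_i\geqslant2$ and $\deg N=(2d+1)\nu-2$. Hence $\sum(n_i-1)=2d\nu-1$. Put $c_i=\sum_{j<i}(n_j-1)$ and
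\[
\theta=\big(s^{2d\nu-n_i-c_i}t^{c_i}\big)_i\colon N\to\OO(2d\nu).
\]
Its first entry is a power of $s$ and its last is a power of $t$, so $\theta$ is surjective. After twisting by $-2$ it is bijective on global sections, so $\ker\theta$ is ample.

By the claim, some hypersurface of degree $2d$ contains $\gamma$ in its smooth locus with normal bundle $\ker\theta$. Thus $\gamma$ is very free on it. Its deformations are unobstructed, so it deforms to a very free curve in the smooth locus of a general hypersurface.
\end{proof}

\section{The example}

In this section we construct $T$ and prove Theorem \ref{TechTh}.

Let $S$ be the blow up of $\PP^2$ at all $\mathbb F_p$-points. Let $\Delta\subset S$ be the disjoint union of the proper transforms of all $\mathbb F_p$-lines. Choose $L$ such that $\ell L-\Delta$ is very ample and $K_S+(\ell-1)L$ is ample, and let $C\in|\ell L-\Delta|$ be general. The cyclic cover of degree $\ell$ branched along $\Delta+C$ has only $A_{\ell-1}$ singularities. Let $T$ be its minimal resolution. Then $G$ acts on $T$, and $K_T$ is nef.

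\begin{Lemma}[cf.\ \cite{AZ}]\label{Config}
If the pair $(S,\Delta)$ lifts to $\Lambda$, then $p=0$ in $\Lambda$.
\end{Lemma}
\begin{proof}
By Lemma \ref{Push} the lifting of $S$ maps to a lifting of $\PP^2$, which is $\PP^2_\Lambda$. Each exceptional curve lifts, as $H^1(\PP^1,\OO(-1))=0$, and is mapped to a $\Lambda$-point. Each lifted component of $\Delta$ is embedded as a line. So all $\mathbb F_p$-points and lines lift, with their incidences.

Choose coordinates in which the three coordinate points and $(1:1:1)$ lift to the points with the same coordinates. By joining points and intersecting lines, the same holds for $(1:1:0)$. Suppose that it holds for $(j:0:1)$, where $j\in\ZZ$. The line through $(j:0:1)$ and $(1:1:0)$ meets the line through $(1:0:0)$ and $(1:1:1)$ at $(j+1:1:1)$. Projecting from $(0:1:0)$ gives $(j+1:0:1)$. Thus it holds for all $j\geqslant 0$. Comparing $j=0$ and $j=p$ gives $p=0$.
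\end{proof}

\begin{proof}[Proof of Theorem \ref{TechTh}]
The variety $X(T')$ is the quotient of the smooth variety $\widehat F^\ell\times T'$ by $\mathbb G_m^\ell\rtimes G$. The stabilizers have order prime to $p$ and at most $\ell b^\ell$. They are trivial outside a subset of codimension $\geqslant n/3$. This follows from Lemma \ref{Fbasic}, together with the fact that the fixed locus of $G$ in $F^\ell$ is the diagonal. So for large $n$ Lemma \ref{Mult} applies to the \'etale charts of the quotient stack, and orders of base ideals can be computed on $\widehat F^\ell\times T'$. This proves the first assertion. It also shows that $F^\ell\times T'\to X(T')$ is \'etale in codimension $2$.

(i) By Lemma \ref{Fbasic} we have $\operatorname{Cl}(F^\ell\times T)=\ZZ^\ell\oplus\operatorname{Pic}T$. The pullback of $\MM$ is $G$-invariant, so it is given by a subspace of
\[
\mathcal R_\nu^{\otimes\ell}\otimes H^0(T,N)
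\]
for some $\nu$ and some line bundle $N$. Here $\nu>0$ because $\MM$ is birational. Put $c=1/\nu$.

The coefficients of the elements of this subspace span a $G$-invariant mobile subsystem of $|N|$. Resolve its base locus by blowing up $G$-orbits. We get a model $T'$ over $T$ on which the transform $\MM'$ is given by a subspace of $\mathcal R_\nu^{\otimes\ell}\otimes H^0(T',N')$ whose coefficients generate $N'$. In particular $N'$ is nef. For every $t\in T'$ some element of this subspace is nonzero on $\widehat F^\ell\times\{t\}$. By Lemma \ref{Order} the base ideal has order at most $\nu/2$ everywhere. Hence $(X(T'),c\MM')$ is canonical by Lemma \ref{Mult}.

The pullbacks of $K_{X(T')}+c\MM'$ and of $K_{T'}+cN'$ to $F^\ell\times T'$ agree. Suppose that $(K_{T'}+cN')\cdot E<0$ for a curve $E$. Then $K_{T'}\cdot E<0$. Since $K_T$ is nef, $E$ is exceptional over $T$, and so is a $(-1)$-curve. The curves in its $G$-orbit are disjoint, by negative definiteness, and we contract them. The result is again a model over $T$, and the image of $N'$ is nef. The old divisor $K+c\MM'$ is the pullback of the new one plus an effective exceptional divisor, so the new pair is canonical. After finitely many steps $K+c\MM'$ is nef.

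(ii) Suppose that $X(T')$ lifts to $\Lambda$. Over the locus where it is \'etale, the cover $F^\ell\times T'\to X(T')$ lifts together with its $G$-action. By Lemma \ref{Push} we get an equivariant lifting of the whole Cohen--Macaulay variety $F^\ell\times T'$. Since $H^1(F^\ell,\OO)=0$, the same lemma gives an equivariant lifting $\mathcal T$ of $T'$.

The morphism $\rho\colon T'\to S$ satisfies $R^1\rho_*\OO=0$ and $(\rho_*\OO)^G=\OO_S$. As $\ell\neq p$, the sheaf $(\rho_*\OO_{\mathcal T})^G$ is a direct summand of $\rho_*\OO_{\mathcal T}$, and it defines a lifting $\mathcal S$ of $S$.

Also because $\ell\neq p$, the fixed scheme $\mathcal T^G$ is smooth over $\Lambda$. The ramification curve above $\Delta$ is a union of connected components of its special fiber, and maps isomorphically onto $\Delta$. The corresponding components of $\mathcal T^G$ therefore embed in $\mathcal S$ as a lifting of $\Delta$. By Lemma \ref{Config} we have $p=0$ in $\Lambda$.
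\end{proof}

\section{Descent of liftings}

This section does not depend on the example, and $n$ now denotes $\dim X$.

\begin{Prop}\label{Descent}
In the situation of Lemma \ref{NF}, assume that $X$ is Cohen--Macaulay and smooth in codimension $2$.
\begin{enumerate}[(i)]
\item If $Y$ lifts to $W_2(k)$, then so does $X$.
\item Suppose that $H^2(Y,\OO_Y)=0$, and that $Y$ lifts formally to a complete discrete valuation ring $(R,\mathfrak m)$ of characteristic zero with residue field $k$. Then $X$ lifts to $R/\mathfrak m^i$ for every $i$.
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Proposition \ref{Descent} (i)]
Over a two-dimensional regular local ring, indeterminacy is eliminated by blowing up closed points. Apply this at the codimension $2$ points of $X$ and spread out. We get a smooth open set $X^\circ\subset X$ with complement of codimension $\geqslant3$, and a composition $g\colon W\to X^\circ$ of blow ups with smooth centers, such that $f\colon W\to Y$ is a morphism.

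Lemma \ref{NF} gives $K_{W/Y}\leqslant K_{W/X^\circ}$. So there is a map
\[
\psi\colon f^*T_Y=f^*(\Omega_Y^{n-1}\otimes\omega_Y^{-1})\to T_W(K_{W/Y})\to g^*T_{X^\circ}(K_{W/X^\circ}).
\]
The composition $\psi\circ df$ is $dg$ followed by the natural inclusion, since this holds at the generic point.

For a smooth variety $V$, let $o_V\in H^2(V,T_V)$ be the obstruction to lifting to $W_2(k)$. By functoriality, $df(o_W)=f^*o_Y=0$ and $dg(o_W)=g^*o_{X^\circ}$. Hence $o_{X^\circ}$ is killed by
\[
H^2(X^\circ,T_{X^\circ})\to H^2\big(W,g^*T_{X^\circ}(K_{W/X^\circ})\big).
\]
This map is bijective, because $Rg_*\OO(K_{W/X^\circ})=\OO_{X^\circ}$. So $X^\circ$ lifts, and $X$ lifts by Lemma \ref{Push}.
\end{proof}

For (ii) we use the following theorem.

\begin{Th}[{\cite[Theorem 1.3(1)]{Bh}}]\label{Bhatt}
Let $R$ be as above, let $\mathcal W$ be a proper flat integral $R$-scheme, and let $P$ be a big and semiample line bundle on it. There is a finite surjective morphism $\mathcal Z\to\mathcal W$ such that pullback kills the torsion of $H^*(\mathcal W,P^{-1})$.
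\end{Th}

An \emph{alteration} is a generically finite surjective morphism $h\colon Z\to Y$, possibly inseparable, with $Z$ normal and projective. We write $\Tr\colon h_*\omega_Z\to\omega_Y$ for the Grothendieck trace, which is generically surjective. Let $\YY$ be a smooth projective $R$-scheme with special fiber $Y$. For a line bundle $\LL$ on $\YY$ we write $L=\LL|_Y$, and call a section of $L$ \emph{liftable} if it comes from $H^0(\YY,\LL)$.

The next lemma is a version of the lifting of $+$-stable sections in \cite{BMP,TY}.

\begin{Lemma}\label{Lift}
Let $\LL,\LL'$ be line bundles on $\YY$ and let $t\in\QQ_{>0}$. Let $\mathfrak b\subset\OO_Y$ be the base ideal of the liftable sections of $L'$, and assume $\mathfrak b\neq0$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $L-tL'$ is ample;
\item $\LL=\LL'$, $t=1$, and the liftable sections of $L'$ define a generically finite map.
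\end{enumerate}
Then there is an alteration $h\colon Z\to Y$ with $\mathfrak b\OO_Z=\OO(-\Phi)$, where $\Phi$ and $t\Phi$ are Cartier, such that all sections in
\[
\Tr H^0\big(Z,\omega_Z(h^*L-t\Phi)\big)\subset H^0(Y,K_Y+L)
\]
are liftable. The same then holds for every alteration dominating $Z$.
\end{Lemma}
\begin{proof}
Let $\mu\colon\mathcal W\to\YY$ be the normalized blow up of the base ideal of $\LL'$, and let $\mathcal E$ be the Cartier divisor defined by this ideal. After a finite cover we may assume that $t\mathcal E$ is Cartier. In both cases $P=\mu^*\LL-t\mathcal E$ is big and semiample. Take $\mathcal Z$ from Theorem \ref{Bhatt}. Since $\mathfrak b\neq0$, the map $\mathcal Z\to\YY$ is finite over the generic point of $Y$. Let $Z$ be the normalization of a reduced component of the special fiber which dominates $Y$.

Put $J=H^n(\YY,\LL^{-1})$, so that $J\otimes k=H^n(Y,L^{-1})$. The composition
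\[
J\to J\otimes k\to H^n(Z,P^{-1})
\]
factors through $H^n(\mathcal W,P^{-1})\to H^n(\mathcal Z,P^{-1})$, so it kills the torsion of $J$. By duality, a section in the image of $\Tr$ is a linear form on $J\otimes k$ which factors through $H^n(Z,P^{-1})$. It thus comes from the free module $J/\mathrm{torsion}$, and lifts to
\[
\operatorname{Hom}_R(J,R)=H^0(\YY,\omega_{\YY/R}\otimes\LL).
\]
Passing to a further alteration can only decrease the image of $\Tr$.
\end{proof}

To see that there are enough traces we use the Frobenius regularity argument of Keeler and Schwede \cite{Ke,Sch}.

\begin{Lemma}\label{Jets}
Let $X$ be a normal projective variety with a very ample divisor $H$. Let $D$ be a Weil divisor and $B\geqslant0$ a $\QQ$-divisor such that $D-B-(n+1)H$ is $\QQ$-Cartier and ample. Let $h\colon Z\to X$ be an alteration such that $P=h^*(D-B)$ is Cartier. Then
\[
\Tr H^0(Z,\omega_Z(P))\subset H^0(X,K_X+D)
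\]
generates $1$-jets at every smooth closed point $x$ with $\mult_xB<1$.
\end{Lemma}
\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius morphism, let $q=p^e$, and put $\mathcal G=\mathrm{Fr}^e_*h_*\omega_Z(qP)$. The trace $\mathcal G\to\omega_X(D)$ factors through $h_*\omega_Z(P)$. For large $q$ and $1\leqslant i\leqslant n$ we have
\[
H^i\big(\mathcal G(-(i+1)H)\big)=H^i\big(h_*\omega_Z(qP)\otimes\OO(-q(i+1)H)\big)=0.
\]
This is Serre vanishing, applied to each residue of $q$ modulo the Cartier index of $D-B$. So $\mathcal G(-H)$ is $0$-regular, hence globally generated.

Trivialize $D$ near $x$. The image of $h_*\omega_Z$ contains $u\omega_X$ for some function $u\neq0$. Then the image of $h_*\omega_Z(-qh^*B)$ contains $uv\omega_X$, where $v$ is an equation of $\lceil qB\rceil$. For large $q$ the function $uv$ has order less than $q$, so $uv\notin\mathfrak m_x^{[q]}$. Therefore the trace of $\mathrm{Fr}^e$ maps $uv\omega_X$ onto $\omega_X$ at $x$.

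It follows that some global section of $\mathcal G(-H)$ has trace nonzero at $x$. Its products with the sections of $H$ give all $1$-jets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Descent} (ii)]
Since $H^2(Y,\OO_Y)=0$, all line bundles lift. So the formal lifting comes from a smooth projective $R$-scheme $\YY$.

\emph{Step 1: an adjoint divisor.} Let $W,f,g$ be as in Lemma \ref{NF}. Take an ample divisor $H_0$ on $X$ and put $H_Y=f_*g^*H_0$. By the negativity lemma $f^*H_Y-g^*H_0$ is effective. It is $f$-exceptional, hence $g$-exceptional. Choose rational $\delta,\varepsilon>0$ such that $H_0+\delta K_X$ and
\[
A=cM+\varepsilon(H_Y+\delta K_Y)
\]
are ample. Within its $\QQ$-linear equivalence class, take $A$ to be a general smooth very ample divisor divided by an integer $\geqslant2$. Then $(Y,A)$ is terminal. Put $B=\varphi_*A$. The divisor $K_X+B$ is ample, and by Lemma \ref{NF} the $g$-exceptional divisor
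\[
N=f^*(K_Y+A)-g^*(K_X+B)
\]
satisfies $N\geqslant\varepsilon\delta(f^*K_Y-g^*K_X)\geqslant0$.

Let $\Sigma\subset X$ be a subvariety of codimension $2$, and let $E$ be the divisor obtained by blowing up its generic point. Then
\[
1-\mult_\Sigma B=a(E,Y,A)+\ord_EN.
\]
Both summands are nonnegative. The first is positive if $E$ is exceptional over $Y$, and otherwise the second is at least $\varepsilon\delta$. Hence the open set $X^\circ$ of smooth points with $\mult_xB<1$ has complement of codimension $\geqslant3$.

Choose $r\geqslant2$ such that $rA$ is integral and $H=r(K_X+B)$ is very ample. Put $D=r(K_Y+A)$. Then $f^*D=g^*H+rN$, and $H^0(Y,jD)=H^0(X,jH)$ for all $j\geqslant0$.

\emph{Step 2: Siu's induction.} Choose a very ample divisor $C$ on $Y$ with $H^1(Y,C)=0$, so positive that Lemma \ref{Jets} applies on $Y$, with zero boundary, to $C+iK_Y$ and $C+iK_Y+rA$ for $0\leqslant i<r$. Fix liftings of $C$ and $rA$, and lift $K_Y$ to $\omega_{\YY/R}$. This fixes liftings of all their integral combinations. Put
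\[
L_{j,i}=jD+C+iK_Y,\qquad j\geqslant0,\quad 0\leqslant i<r.
\]
Let $0\neq s\in H^0(Y,D)$. We claim that the liftable sections of $L_{j,i}$ define a generically finite map, and that their base ideal contains $\OO(-j\operatorname{div}s)$.

This holds for $L_{0,0}=C$, all of whose sections lift. Assume it for $L'=L_{j,i}$. Put $L=L'$ if $i<r-1$, and $L=L'+rA$ if $i=r-1$. Then $K_Y+L$ is $L_{j,i+1}$ or $L_{j+1,0}$ respectively. Apply Lemma \ref{Lift} with $t=1$. As $\Phi\leqslant jh^*\operatorname{div}s$, the liftable sections of $K_Y+L$ include
\[
s^j\cdot\Tr H^0\big(Z,\omega_Z(h^*(L-jD))\big).
\]
The second factor generates $1$-jets everywhere, by Lemma \ref{Jets}. The claim follows by induction.

\emph{Step 3: removing $C$.} Put $m=n+2$, $\lambda=m-1/r$ and
\[
L=mD-K_Y=\lambda D+A.
\]
Put $L'=jD+C$ and $t=\lambda/j$, where $j$ is so large that $L-tL'=A-tC$ is ample. Take $Z$ from Lemma \ref{Lift}. We may assume that it dominates $W$ and that the pullback of $\lambda H$ is Cartier. We omit pullbacks to $Z$ from the notation.

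Step 2 holds for every $s$, and $|H|$ is free, so $\Phi\leqslant jrN$. Thus we have inequalities of divisors
\[
L-t\Phi\geqslant\lambda H+A\geqslant\lambda H=(mH-K_X)-B.
\]
Regard all sections as rational $n$-forms. The inequalities show that $\Tr H^0(Z,\omega_Z(\lambda H))$ consists of liftable elements of $H^0(Y,mD)=H^0(X,mH)$. Since $\lambda>n+1$, Lemma \ref{Jets} shows that these elements generate the $1$-jets of $\OO_X(mH)$ at every point of $X^\circ$.

\emph{Step 4: the lifting.} Let $\Lambda=R/\mathfrak m^i$. Let $\iota\colon U\to X^\circ$ be the open subset on which $\varphi^{-1}$ is an open immersion. Its complement has codimension $\geqslant2$. Let $\mathcal U\subset\YY_\Lambda$ be the corresponding open subscheme.

For a closed point $x\in X^\circ$, Step 3 gives liftable sections $s_0,\dots,s_n$ such that $s_0$ does not vanish on an affine neighborhood $V$ of $x$ and the ratios $s_j/s_0$ define an \'etale map $V\to\mathbb A^n$. This map lifts uniquely to an \'etale map $\mathcal V\to\mathbb A^n_\Lambda$. The lifted sections define an \'etale map $\mathcal U|_{U\cap V}\to\mathbb A^n_\Lambda$. By uniqueness, $\mathcal U|_{U\cap V}\cong\mathcal V|_{U\cap V}$. Since $V\setminus U$ has codimension $\geqslant2$, we get $(\iota_*\OO_{\mathcal U})|_V\cong\OO_{\mathcal V}$.

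Hence $\iota_*\OO_{\mathcal U}$ defines a lifting of $X^\circ$. By Lemma \ref{Push} it extends to $X$.
\end{proof}

\section{Varieties with no liftable birational model}

In this section we prove Theorem \ref{MainTh}. We return to the notation of Sections 3 and 4.

The variety $(\widetilde F^\ell\times T)/G$ has tame cyclic quotient singularities, so it has a projective resolution $\widetilde X$ by \cite{Be}. This is a smooth projective model of $X(T)$.

\begin{Lemma}\label{H2}
Every smooth projective variety $Y$ birational to $\widetilde X$ has $H^2(Y,\OO_Y)=0$.
\end{Lemma}
\begin{proof}
By \cite{CR}, the cohomology of $\OO$ is a birational invariant of smooth projective varieties, and it is unchanged by resolving the quotient of a smooth variety by a group of order prime to $p$. So
\[
H^2(Y,\OO)=H^2(\widetilde F^\ell\times T,\OO)^G=H^2(T,\OO)^G=H^2(S,\OO)=0.\qedhere
\]
\end{proof}

\begin{Lemma}\label{SRC}
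The variety $\widetilde X$ is separably rationally connected.
\end{Lemma}
\begin{proof}
Consider the maps $u$ from $\PP^1$ to the smooth locus of $F$ such that all summands of $u^*T_F$ have degree $\geqslant2\ell-1$. They exist: compose the curve of Lemma \ref{Free} with a cover of $\PP^1$. Let $\mathcal H$ be a component of the smooth scheme parametrizing them. Evaluation at any $2\ell$ distinct points is a smooth morphism $\mathcal H\to F^{2\ell}$.

Choose a generator $\tau$ of $k(T)$ over $k(\PP^2)$. For $u\in\mathcal H$ the rational map
\[
T\dashrightarrow F^\ell\times T,\qquad t\mapsto\big((u(\tau(g^{-1}t)))_{g\in G},\,t\big)
\]
is equivariant. It defines a rational section $\sigma_u$ of $\widetilde X\to\PP^2$. For general $s_1,s_2\in\PP^2$, the function $\tau$ takes $2\ell$ distinct values on their preimages. Therefore the map
\[
\mathcal H\times\PP^2\times\PP^2\dashrightarrow\widetilde X\times\widetilde X,\qquad (u,s_1,s_2)\mapsto(\sigma_u(s_1),\sigma_u(s_2))
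\]
is dominant and separable. It is the two-point evaluation map of a family of rational curves, namely the images under $\sigma_u$ of the lines through $s_1$ and $s_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTh}]
Take $n=6m/\ell$. Then $\widetilde X$ has dimension $6m+2$, and it is separably rationally connected by Lemma \ref{SRC}. Let $Y$ be a smooth projective variety birational to it. The construction is compatible with extensions of $k$, so we may assume that any lifting of $Y$ has residue field $k$.

Apply Theorem \ref{TechTh} (i) to the transform of a very ample linear system on $Y$. We get a model $T'$ such that $Y\dashrightarrow X(T')$ satisfies the hypotheses of Proposition \ref{Descent}. If $Y$ lifts to $W_2(k)$, then so does $X(T')$. If $Y$ lifts formally to $R$, then by Lemma \ref{H2} and the same proposition $X(T')$ lifts to $R/p\mathfrak m$. In both rings $p\neq0$, which contradicts Theorem \ref{TechTh} (ii).
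\end{proof}

\begin{Remark}
We have not tried to make the dimension small, and Question \ref{Q} for threefolds is not settled here. The proof also says nothing about non-projective models, or about varieties which are only stably birational to $\widetilde X$.
\end{Remark}

\end{document}
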